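\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{parskip}
\usepackage[title]{appendix}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\dep}{\mathsf{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}
\title{\normalsize\textbf{HAUSDORFF MEASURE OF THE NODAL SETS OF NEUMANN LAPLACE EIGENFUNCTIONS IN LIPSCHITZ DOMAINS}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $u_\lambda$ be a Neumann Laplace eigenfunction in a bounded Lipschitz domain of $\R^n$. We prove the sharp bound $\HH^{n-1}(\{u_\lambda=0\})\le C\sqrt\lambda$ when the local Lipschitz constant is below a dimensional threshold, and in particular in every $\mathcal C^1$ domain. The bound was previously known in $\mathcal C^{1,1}$ domains. For $n\ge3$ the restriction on the Lipschitz constant cannot be removed: we construct a bounded Lipschitz domain with a Neumann eigenfunction whose nodal set has infinite measure.
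\end{abstract}

\section{Introduction}

Yau's conjecture \cite{Yau} predicts that a solution of $\Delta u+\lambda u=0$ on a closed $n$ dimensional Riemannian manifold satisfies
\[
c\sqrt\lambda\le \HH^{n-1}(\{u=0\})\le C\sqrt\lambda .
\]
Donnelly and Fefferman \cite{DF1} settled the real analytic case. For smooth metrics, Logunov proved a polynomial upper bound \cite{L1} and the lower bound \cite{L2}. Recent preprints \cite{OAI} announce that the upper bound holds on smooth surfaces and fails for some smooth metrics in higher dimensions. In a Euclidean domain the equation is analytic, so the difficulty lies at the boundary. For the Dirichlet condition, Logunov, Malinnikova, Nadirashvili and Nazarov \cite{LMNN} proved the upper bound in Lipschitz domains with small constant, and Zhu and Zhuge \cite{ZZ} proved it in quasiconvex domains.

This paper concerns the nonzero real weak solutions $u_\lambda\in H^1(\Omega)$ of
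\begin{equation}\label{Neu}
\begin{cases}\Delta u+\lambda u=0&\text{in }\Omega,\\ \partial_\nu u=0&\text{on }\partial\Omega,\end{cases}
\end{equation}
where $\Omega\subset\R^n$ is a bounded domain. We write $Z_u$ for the set of interior zeros of $u$. We say that $\Omega$ has \emph{local Lipschitz constant} $\eps$ if, near each boundary point and after a rotation, it is the region above the graph of an $\eps$-Lipschitz function. A \emph{Lipschitz domain} has this property for some $\eps$, and a $\mathcal C^1$ domain has it for every $\eps>0$.

\begin{theorem}\label{T1}
For every $n\ge2$ there is $\eps(n)>0$ with the following property. If $\Omega\subset\R^n$ is a bounded domain with local Lipschitz constant $\eps(n)$, then there is $C=C(\Omega)$ such that every eigenfunction of \eqref{Neu} satisfies
\begin{equation}\label{Bound}
\HH^{n-1}(Z_{u_\lambda})\le C\sqrt\lambda .
\end{equation}
\end{theorem}

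One would like to have \eqref{Bound} in all Lipschitz domains. Our second result shows that this is false, and that no other function of $\lambda$ can replace $\sqrt\lambda$.

\begin{theorem}\label{T2}
For every $n\ge3$ there are a bounded Lipschitz domain $\Omega\subset\R^n$ and an eigenfunction $u$ of \eqref{Neu}, with $\lambda=1$, such that $\HH^{n-1}(Z_u)=\infty$. This eigenfunction vanishes to infinite order at a boundary point.
\end{theorem}

We do not settle the case of planar domains with large Lipschitz constant.

For analytic boundaries, \eqref{Bound} is due to Donnelly and Fefferman \cite{DF2}; see also Zhu \cite{Zhu}. Fazliani \cite{F} and Chen and Yang \cite{CY} obtained it for $\mathcal C^{1,1}$ boundaries, and Liu, Tian and Yang \cite{LTY} recently treated the Robin condition in the same class. In a $\mathcal C^{1,1}$ domain one can reflect the solution and get an equation with Lipschitz coefficients. Below that regularity the reflected coefficients are too rough for the general theory of unique continuation \cite{P,M}. The boundary term that gives frequency monotonicity for the Dirichlet problem in star-shaped domains \cite{KN} also has the wrong sign for the Neumann problem.

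We therefore apply a Carleman estimate only in the interior, cutting off one wavelength away from the boundary. Hardy's inequality and a Liouville theorem absorb the resulting error. This gives the three-ball inequality of Section 2. Sections 3, 4 and 5 deduce Theorem \ref{T1} from it by adapting the subdivision scheme of \cite{LMNN}, which rests on Logunov's hyperplane lemma \cite{L1}.

The Liouville theorem fails on a corrugated boundary, which carries Rayleigh--Bloch surface waves \cite{LM}. In Section 6 we corrugate a narrow cone and pass from one such wave to a finer one infinitely often, which proves Theorem \ref{T2}. The idea of gaining decay through a succession of modes comes from the counterexamples of Pli\'s \cite{P} and Miller \cite{M}; there the coefficients vary, while here only the boundary does. Appendix A constructs the surface waves, and Appendix B proves the Carleman estimate in the cone.

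\section{Extension and Growth Near the Boundary}

\subsection*{Harmonic Extension}
Put $d=n+1$. The function $h(x,t)=u_\lambda(x)e^{\sqrt\lambda t}$ is harmonic in $\Omega\times\R\subset\R^d$ and satisfies the Neumann condition. We therefore work in
\[
D=\{x\in\R^d:\delta(x)>0\},\qquad \delta(x)=x_d-f(x'),
\]
where $f:\R^{d-1}\to\R$ is $\eps$-Lipschitz and $\eps\le1/10$. We call $h$ \emph{Neumann harmonic in a ball} $B$ if $h\in H^1_{loc}(B\cap\bar D)$ and $\int_D\nabla h\cdot\nabla v=0$ for all $v\in\mathcal C_c^\infty(B)$. We write $B_r=B(0,r)$ and
\[
M(p,r)=\sup_{B(p,r)\cap D}|h|,\qquad L(p,r)=\log M(p,r).
\]
In the local results of Sections 2--5, constants depend only on $d$ and on their subscripts.

The shear $x\mapsto(x',\delta(x))$, followed by even reflection, turns $h$ into a solution of a divergence form equation with measurable coefficients $I+O(\eps)$. The De Giorgi--Nash--Moser estimates thus give $M(p,r)^2\le Cr^{-d}\int_{B(p,3r/2)\cap D}h^2$. They also give the following \emph{compactness property}. If $f_j(0)=0$, $\eps_j\to0$, and the Neumann harmonic functions $h_j$ are locally bounded in $L^2$, then a subsequence of the sheared and reflected functions converges locally uniformly to a harmonic function that is even in $x_d$.

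\subsection*{A Three-Ball Inequality}
We first show that a Neumann harmonic function cannot decay exponentially away from an almost flat boundary.

\begin{lemma}\label{Liouville}
For $a,\gamma\in(0,1)$ there is $K\ge20$ such that the following holds. If $f(0)=0$, $\eps\le1/K$, $h$ is Neumann harmonic in $B_K$, and $\zeta\in\R^d$ satisfies $|\zeta|\le2$ and $\zeta_d\ge a$, then
\[
\int_{B_{10}\cap D}h^2\le\gamma\int_{B_K\cap D}\frac{e^{2\zeta\cdot x}h^2}{(1+|x|)^{d+1}} .
\]
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $K\to\infty$ and left side equal to $1$. By compactness we obtain a limit vector $\zeta$ and an entire harmonic function $h\not\equiv0$, even in $x_d$, whose weighted integral over $\{x_d>0\}$ is finite. The mean value property gives
\[
|h(x)|\le C(1+|x|)^{d+1}e^{-\zeta'\cdot x'-a|x_d|}.
\]
The derivative estimates in balls of radius $k$ then give $|\partial_d^kh(x',0)|\le C(x')^{k+1}$. Hence $s\mapsto h(x',s)$ is an entire function of exponential type that decays exponentially on the real line. Its Fourier transform is real analytic, and has compact support by the Paley--Wiener theorem. Thus $h\equiv0$, a contradiction.
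\end{proof}

\begin{prop}\label{ThreeBall}
For every $A\ge8$ there are $\eps_A,C_A>0$ such that the following holds when $\eps\le\eps_A$. Let $p\in D$, $\rho=\delta(p)$ and $8\rho\le R\le A\rho$. Let $h\not\equiv0$ be bounded and Neumann harmonic in $B(p,R)$. Then, for $\rho\le r\le R/8$,
\[
L(p,r)-L(p,\rho/4)\le\big(2L(p,R)-2L(p,R/8)+C_A\big)\log\frac{16r}\rho .
\]
\end{prop}

\begin{proof}
Assume $p=0$, $\rho=1$ and $\eps A\le1/100$, and write $M(r)=M(0,r)$. Let $\tau\ge\tau_A$, where $\tau_A$ is large.

\emph{Step 1.} Let $v\in\mathcal C_c^\infty(D\cap B_A\setminus \bar B_{1/8})$ and $V=|x|^{-\tau}v$. In the coordinates $x=e^t\omega$,
\[
|x|^{2-\tau}\Delta v=V_{tt}+(2\tau+d-2)V_t+\tau(\tau+d-2)V+\Delta_\omega V .
\]
Multiplying by $V_t$ and integrating gives $2\tau\|V_t\|\le\||x|^{2-\tau}\Delta v\|$ in $L^2(dt\,d\omega)$. In $B_A$ we have $|f+1|\le1/100$, so $\partial_t\delta\le-1/2$ wherever $\delta\le1/4$. Each ray therefore meets $D\cap B_A$ in an interval $t<t_*(\omega)$, and $t_*-t\le C_A\delta$ when $|x|\ge1/8$. Hardy's inequality $\int V^2(t_*-t)^{-2}dt\le4\int V_t^2dt$ now gives
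\begin{equation}\label{CH}
\tau^2\int|x|^{-2\tau}\delta^{-2}v^2\,dx\le C_A\int|x|^{-2\tau}|\Delta v|^2\,dx .
\end{equation}

\emph{Step 2.} Set $E=8^{2\tau}M(1/4)^2+(2/R)^{2\tau}M(R)^2$ and
\[
I=\int_{B_{3R/4}\cap\{0<\delta<4/\tau\}}|x|^{-2\tau}h^2,\qquad
J=\int_{D\cap B_R\setminus B_{1/6}}\frac{|x|^{-2\tau}h^2}{(1+\tau\delta)^2}.
\]
Choose a smooth $\chi_1$ that equals $0$ for $\delta\le1/\tau$ and $1$ for $\delta\ge3/\tau$, with $|\nabla^j\chi_1|\le C\tau^j$ for $j\le2$. Choose a radial cutoff $\chi_2$, supported in $1/8<|x|<3R/5$, that equals $1$ for $1/6\le|x|\le R/2$. For $v=\chi_1\chi_2h$, the interior gradient estimates bound the right side of \eqref{CH} by $C_A\tau^4(I+E)$. The part of $J$ where $\chi_1\chi_2\ne1$ is at most $I+C_AE$. Hence
\begin{equation}\label{JI}
J\le C_A(I+E).
\end{equation}

\emph{Step 3.} Let $y\in\partial D\cap B_{4R/5}$ and $\zeta=-y/|y|^2$. Then $|\zeta|\le2$, $\zeta_d\ge1/(2A^2)$, and
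\[
|y+x/\tau|^{-\tau}=|y|^{-\tau}e^{\zeta\cdot x+O(K^2/\tau)}\qquad(|x|\le K).
\]
Take $K=K(A,\gamma)$ from Lemma \ref{Liouville}. If $\eps\le1/K$ and $\tau\ge K^2$, that lemma at scale $1/\tau$ gives
\[
\int_{B(y,10/\tau)\cap D}|x|^{-2\tau}h^2\le C\gamma\int_{B(y,K/\tau)\cap D}\frac{|x|^{-2\tau}h^2}{(1+\tau|x-y|)^{d+1}} .
\]
Integrate with respect to $\tau^{d-1}dy'$. Since $\tau^{d-1}\int(1+\tau|x-y|)^{-d-1}dy'\le C(1+\tau\delta(x))^{-2}$, we get $I\le C\gamma J$. Choosing $\gamma$ small in terms of $A$, we deduce from \eqref{JI} that $J\le C_AE$.

\emph{Step 4.} For $1\le r\le R/8$ we have $M(r)^2\le CM(1/4)^2+C_A\tau^2(3r/2)^{2\tau}J$, and so
\begin{equation}\label{tau}
M(r)\le C_A\big[(16r)^\tau M(1/4)+(4r/R)^\tau M(R)\big].
\end{equation}
Define $\tau$ by $2^\tau=\max(2C_A,2^{\tau_A})M(R)/M(R/8)$. For $r=R/8$ the last term of \eqref{tau} is absorbed, and we find $M(R)\le(4R)^\tau M(1/4)$. Inserting this in \eqref{tau} gives $M(r)\le2C_A(16r)^\tau M(1/4)$, which is the assertion.
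\end{proof}

\section{Boundary Cubes and Doubling Index}

Let $Q\subset\R^{d-1}$ be a closed cube with center $c_Q$ and side $\ell(Q)$. Let $\DD_k(Q)$ be the family of its dyadic subcubes of side $2^{-k}\ell(Q)$. Put
\[
x_Q=(c_Q,f(c_Q)),\qquad \widehat Q=\{x:\ x'\in Q,\ 0<\delta(x)\le\ell(Q)\}\subset B(x_Q,d\,\ell(Q)).
\]
We assume that $h$ is bounded and Neumann harmonic in $B(x_Q,20d\,\ell(Q))$ and vanishes on no open set. This assumption passes to dyadic subcubes.

\begin{definition}
The doubling index of $h$ in $Q$ is $\NN(Q)=L(x_Q,20d\,\ell(Q))-L(x_Q,d\,\ell(Q))$.
\end{definition}

In the following almost monotonicity property it is essential that $C_0$ does not depend on the number $k$ of scales.

\begin{lemma}\label{Mono}
There is $C_0=C_0(d)\ge1$ such that the following holds for every $k$, provided $\eps$ is small in terms of $k$. If $p\in\widehat Q$ and $\rho=\delta(p)\ge2^{-k}\ell(Q)$, then
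\begin{equation}\label{Ma}
L(p,r)-L(p,\rho/4)\le(2\NN(Q)+C_k)\log(16r/\rho)\qquad(\rho\le r\le2d\,\ell(Q)).
\end{equation}
If $q\in\DD_j(Q)$ and $j\le k$, then
\begin{equation}\label{Mb}
\NN(q)\le C_0\NN(Q)+C_k .
\end{equation}
\end{lemma}

\begin{proof}
For $R=16d\,\ell(Q)$, inclusion of balls gives $L(p,R)-L(p,R/8)\le\NN(Q)$. So \eqref{Ma} follows from Proposition \ref{ThreeBall}.

For \eqref{Mb}, take $\rho=\ell(q)$, $p=x_q+\rho e_d$ and $r=\min(21d\rho,2d\,\ell(Q))$. Then $L(x_q,d\rho)\ge L(p,\rho/4)$. Also $L(x_q,20d\rho)\le L(p,r)+\NN(Q)$. This is an inclusion of balls when $r=21d\rho$, and otherwise it follows from $L(x_q,20d\rho)\le L(x_Q,d\,\ell(Q))+\NN(Q)$. Now apply \eqref{Ma}.
\end{proof}

\section{Two Subdivision Lemmas}

Put $F(Q)=(\NN(Q)+1)\ell(Q)^{d-1}$ if $h$ has a zero in $\widehat Q$, and $F(Q)=0$ otherwise. Our aim is to find a bounded $k\ge1$ with
\begin{equation}\label{Half}
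\sum_{q\in\DD_k(Q)}F(q)\le\tfrac12F(Q).
\end{equation}
This is trivial when $F(Q)=0$. For cubes of large index we need the stability of the Cauchy problem, in the form given in \cite[Lemma 2]{LMNN}.

\begin{prop}\label{Cauchy}
There is $\theta\in(0,1)$ with the following property. Let $h$ be harmonic in the unit half-ball and $\mathcal C^1$ on its closure, with $|h|,|\nabla h|\le1$. If $|h|,|\nabla h|\le s\le1$ on the flat face, then $|h|\le Cs^\theta$ in the concentric half-ball of radius $1/3$.
\end{prop}

\begin{lemma}\label{Large}
There are dimensional constants $k_1$ and $\NN_1$ such that, if $\eps$ is small enough and $\NN(Q)\ge\NN_1$, then \eqref{Half} holds with $k=k_1$.
\end{lemma}

\begin{proof}
We first show that for $k\ge6$, and $\eps$ small in terms of $k$,
\begin{equation}\label{Min}
\NN_{\min}:=\min_{q\in\DD_k(Q)}\NN(q)\le\frac Ck\NN(Q)+C_k .
\end{equation}
Normalize so that $\ell(Q)=1$, $x_Q=0$ and $M(0,20d)=1$. By \eqref{Mb}, every dyadic subcube of generation at most $k$ has index at least $(\NN_{\min}-C_k)/C_0$, and we may assume that this number is positive. If $q''$ is five generations above $q'$, then $B(x_{q'},20d\,\ell(q'))\subset B(x_{q''},d\,\ell(q''))$. Adding the indices of every fifth ancestor, we obtain
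\[
|h|\le s:=\exp\Big(-\frac{k(\NN_{\min}-C_k)}{5C_0}\Big)\quad\text{on }\{x'\in Q,\ 0<\delta\le2^{-k}\}.
\]
Consider the upper half-ball with center $2^{-k-1}e_d$ and radius $1/4$. If $\eps\le2^{-k}$, interior estimates give $|\nabla h|\le C_k$ in this half-ball and $|\nabla h|\le C_ks$ on its flat face. By Proposition \ref{Cauchy}, $M(p,1/80)\le C_ks^\theta$ for $p=e_d/20$. Now \eqref{Ma} yields
\[
-\NN(Q)=L(0,d)\le L(p,2d)\le\theta\log s+C\NN(Q)+C_k ,
\]
which proves \eqref{Min}.

Fix $k_0\ge6$ so that $C/k_0\le1/(2C_0)$ in \eqref{Min}, and let $k=jk_0$. For a subcube $q$ of generation at most $k$, let $\NN^*(q)$ be the largest index of a dyadic subcube of $q$ of side at least $2^{-k}$. This quantity does not increase on passing to subcubes. If $q\in\DD_{ik_0}(Q)$ and $i<j$, then \eqref{Min} and \eqref{Mb} provide $q'\in\DD_{k_0}(q)$ with $\NN^*(q')\le\NN^*(q)/2+C_k$. The averages $a_i$ of $\NN^*$ over $\DD_{ik_0}(Q)$ therefore satisfy
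\[
a_0\le C_0\NN(Q)+C_k,\qquad a_{i+1}\le\big(1-2^{-k_0(d-1)-1}\big)a_i+C_k .
\]
For a large dimensional $j$ we get $a_j\le\NN(Q)/4+C_k$. The lemma follows with $k_1=k$ and $\NN_1=4C_k+4$.
\end{proof}

\begin{lemma}\label{Small}
There is a dimensional constant $k_2$ such that, if $\eps$ is small enough and $\NN(Q)\le\NN_1$, then \eqref{Half} holds for some $1\le k\le k_2$.
\end{lemma}

\begin{proof}
Otherwise there are $\eps_j\to0$ and functions $h_j$, normalized as above, for which \eqref{Half} fails for all $1\le k\le j$. In particular $F(Q)\ge1$ for each $h_j$. A subsequence converges to a function $h$ that is harmonic in $B_{20d}$ and even in $x_d$, with $\sup_{B_d}|h|\ge e^{-\NN_1}$.

By the classical interior monotonicity of the doubling index, the indices of $h$ in all proper dyadic subcubes of $Q$ are bounded by some number $H$. The analytic function $h(\cdot,0)$ is not identically zero, since $\partial_dh(\cdot,0)=0$. Its zeros in $Q$ thus form a compact null set. Hence, for some $k$, the cubes $q\in\DD_k(Q)$ for which $h$ has a zero in $q\times[0,2^{-k}]$ have total measure less than $1/(2H+4)$. For large $j$, uniform convergence shows that $h_j$ has index at most $H+1$ in these cubes and has $F(q)=0$ in the others. So \eqref{Half} holds for $h_j$, a contradiction.
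\end{proof}

\section{Proof of the Upper Bound}

We use the interior estimate of Donnelly and Fefferman \cite{DF1}; see also \cite[Theorem 1.1]{LLS}. If $h\not\equiv0$ is harmonic in $B(p,2r)$, then
\begin{equation}\label{DF}
\HH^{d-1}(Z_h\cap B(p,r))\le Cr^{d-1}\big(1+L(p,2r)-L(p,r)\big).
\end{equation}

\begin{theorem}\label{Local}
If $\eps$ is below a dimensional constant, then
\[
\HH^{d-1}(Z_h\cap\widehat Q)\le C(\NN(Q)+1)\ell(Q)^{d-1}.
\]
\end{theorem}

\begin{proof}
Choose $k\le\max(k_1,k_2)$ satisfying \eqref{Half}. The part of $\widehat Q$ outside the boxes $\widehat q$, $q\in\DD_k(Q)$, is covered by a bounded number of balls $B(p,\delta(p)/4)$ with $p\in\widehat Q$ and $\delta(p)\ge2^{-k}\ell(Q)$. By \eqref{Ma} and \eqref{DF}, the zeros in this part have measure at most $CF(Q)$. Repeat the procedure in each $q$. Every point of $\widehat Q$ has $\delta>0$, so it is covered after finitely many steps. By \eqref{Half}, the total is at most $CF(Q)\sum_{i\ge0}2^{-i}$.
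\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
If $\lambda=0$ there are no zeros, so assume $\lambda\ge c(\Omega)>0$. Normalize $\sup|u_\lambda|=1$ and let $h$ be the harmonic extension. Cover $\Omega\times[0,1]$, independently of $\lambda$, by finitely many small boxes $\widehat Q_i$ in boundary charts and finitely many balls $B^l$ with $4B^l\subset\Omega\times\R$. Put $\widetilde B^i=B(x_{Q_i}+\ell(Q_i)e_d,\ell(Q_i)/4)$. In all the balls that we use, $|h|\le e^{C\sqrt\lambda}$.

One set of the cover contains a point where $|h|\ge1/2$. If it is $\widehat Q_i$, then $\NN(Q_i)\le C\sqrt\lambda$, and \eqref{Ma} gives $\sup_{\widetilde B^i}|h|\ge e^{-C\sqrt\lambda}$. So in every case $\sup|h|\ge e^{-C\sqrt\lambda}$ on one of the interior balls $B^l,\widetilde B^i$. The interior three-ball inequality, applied along fixed chains of balls, extends this bound to all of them. Hence all the $\NN(Q_i)$, and the doubling indices of all the $B^l$, are at most $C\sqrt\lambda$. Theorem \ref{Local} and \eqref{DF} give $\HH^n(Z_{u_\lambda}\times[0,1])\le C\sqrt\lambda$, and \eqref{Bound} follows.
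\end{proof}

\section{A Nodal Set of Infinite Measure}

It suffices to prove Theorem \ref{T2} for $n=3$, since we can then take the product with a cube. We build an approximate eigenfunction on a corrugated cone, and make it exact by perturbing both the function and the cone.

\begin{definition}
A surface wave is a triple $(f,w,\eta)$ with the following properties. The function $f$ is smooth and $\pi$-periodic, and $\eta>0$. The function $w\not\equiv0$ is smooth on $\{y\in\R^2:y_2\ge f(y_1)\}$, solves $\Delta w+\eta^2w=0$ with the Neumann condition, satisfies $w(y_1+\pi,y_2)=-w(y)$, and decays exponentially as $y_2\to\infty$. The refinement of $(f,w,\eta)$ is the surface wave $(f(3\,\cdot)/3,\ w(3\,\cdot),\ 3\eta)$.
\end{definition}

The following lemma is proved in Appendix A.

\begin{lemma}\label{Waves}
There are $\kappa\in(0,1)$ and surface waves $(f_s,w_s,\eta_s)$, $0\le s\le1$, with $\eta_s<1$, which depend smoothly on $s$, are constant near both endpoints, and have the following properties.

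\textnormal{(a)} The wave at $s=1$ is the refinement of the wave at $s=0$. The function $w_s(y)$ and all its derivatives in $(s,y)$ are $O(e^{-\kappa y_2})$.

\textnormal{(b)} Fix $\sigma_0>0$ and let $q_m=\cosh^2\sigma_0/\cosh^2(\sigma_0+y_2/m)$. For large $m$ there are $\tilde\eta=\eta_0+O(1/m)$ and a Neumann solution $Y$ of $\Delta Y+\tilde\eta^2q_mY=0$ in $\{y_2>f_0(y_1)\}$, with $Y(y_1+\pi,y_2)=-Y(y)$, such that $Y-w_0$ and all its derivatives are $O(m^{-1}e^{-\kappa y_2})$.
\end{lemma}

We extend the family to $s\in\R$. It is constant for $s\le0$, and for $s\ge0$ the wave at $s+1$ is the refinement of the wave at $s$.

\subsection*{The Approximate Eigenfunction}
Four large parameters are chosen in the order $b,\Lambda,m,T$. The number $b$ depends only on the family and is fixed in Appendix B. The integer $m$ is always large in terms of $\Lambda\ge2$, and $T\ge5$. \emph{Unless stated otherwise, constants do not depend on $\Lambda$, $m$ or $T$.}

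Write $x=e^t\omega\in\R^3$, where $\omega\in S^2$ has polar angle $\vartheta$ and longitude $\theta$. In the conformal coordinate $\sigma=-\log\tan(\vartheta/2)$ we have $\sin\vartheta=1/\cosh\sigma$. Let $\vartheta_0=\kappa/(4b)$ correspond to $\sigma_0$, and put $a=\sin\vartheta_0$ and $y=(m\theta,m(\sigma-\sigma_0))$. Then
\begin{equation}\label{Lap}
|x|^2\Delta=\partial_t^2+\partial_t+m^2\cosh^2\sigma\,\Delta_y .
\end{equation}
Thus $Y$ is a Neumann eigenfunction of a corrugated spherical cap, the singularity at the pole being removable. Its eigenvalue is $m^2\tilde\eta^2/a^2=:N_0(N_0+1)$, where $N_0=m\eta_0/a+O(1)$.

Let $\mathsf j(r)$ be the multiple of the Bessel function $r^{-1/2}J_{N_0+1/2}(r)$ that behaves like $r^{N_0}$ at $0$, so that $(\Delta+1)(\mathsf jY)=0$. Let $R$ be the first positive zero of $\mathsf j'$; the radial equation gives $R>N_0$. The power series shows that $e^{-N_0t}\mathsf j(e^t)-1$ and its derivatives are $O(1/m)$ for $t\le1$.

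Put $s(t)=-3(t+T)$ and define
\[
\Omega_0=\{0<|x|<R,\ y_2>f_{s(t)}(y_1)\},\qquad \Gamma=\{0<|x|<R,\ y_2=f_{s(t)}(y_1)\},
\]
where $y_2=+\infty$ on the positive $x_3$-axis. The frequency, the logarithmic amplitude and the wavelength are
\[
N(t)=N_0+\frac ma(\eta_{s(t)}-\eta_0),\qquad \Phi(t)=\int_0^tN,\qquad \varrho=\frac{e^t}{N}.
\]
We have $|N^{(j)}|\le C_jN$, where $C_j$ depends only on $j$ and the family, and
\begin{equation}\label{alpha}
N\asymp m\max(1,e^{-\alpha(t+T)}),\qquad \alpha=3\log3>3 .
\end{equation}
Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Set
\[
u_0=\chi(t+T)\,\mathsf j(e^t)Y(y)+(1-\chi(t+T))\,e^{\Phi(t)}w_{s(t)}(y).
\]
In $\{t>-4\}$ none of these objects depends on $T$.

The surface $\Gamma$ has the form $\vartheta=\Theta(t,\theta)$, with
\begin{equation}\label{Theta}
|\Theta-\vartheta_0|+|\partial_t\Theta|\le C/N,\qquad|\partial_\theta\Theta|\le C .
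\end{equation}
So $e^t\sin\Theta$ increases with $t$, and the $x_3$-component of the inner unit normal is at least $c>0$. Therefore $\Omega_0$ is the intersection of $B_R$ with the region above a Lipschitz graph, \emph{whose Lipschitz constant does not depend on $\Lambda,m,T$}. The graph meets $\partial B_R$ orthogonally, so $\Omega_0$ is a Lipschitz domain.

Our Carleman weight $\phi$ is defined by
\[
\beta=\tfrac b2(\vartheta_0^2-\vartheta^2),\qquad \dep=C'+N\beta,\qquad\phi=\Phi-\dep,
\]
where the constant $C'$ is chosen so that $\dep\ge1$ on $\Omega_0$. Then $\dep\asymp1+\dist(x,\Gamma)/\varrho$ measures the depth in wavelengths. We claim that
\begin{equation}\label{Err}
\varrho^2|(\Delta+1)u_0|\le CN^{-1}e^{\phi-\dep}\ \text{ in }\Omega_0,\qquad
\varrho|\partial_\nu u_0|\le CN^{-1}e^{\phi}\ \text{ on }\partial\Omega_0,
\end{equation}
and that both errors vanish for $t\ge1-T$. The last statement is clear. For $t\le1-T$, let $k=\max(0,\lfloor s(t)\rfloor)$. By \eqref{Lap},
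\[
|x|^2(\Delta+1)(e^\Phi w_s)=e^\Phi\big[(N^2-m^2\eta_s^2\cosh^2\sigma)w_s+O(Ne^{-\kappa3^ky_2})\big].
\]
Since $N=m\eta_s/a+O(1)$, the coefficient of $w_s$ is $O\big(N(1+3^k|y_2|)e^{2|y_2|/m}\big)$. The bracket is therefore $O(Ne^{-\kappa3^ky_2/2})$. Next, $N\le3^km/a$, and $\beta\le b\vartheta_0a(\sigma-\sigma_0)$ for $\sigma\ge\sigma_0$. Hence $\dep\le C+\kappa3^ky_2/4$, which gives the first bound for $e^\Phi w_s$. The second holds because $w_s$ satisfies the Neumann condition on each spherical section, and the radial component of the normal to $\Gamma$ is $O(1/N)$ by \eqref{Theta}. Finally, for $-T\le t\le1-T$, the difference $\mathsf jY-e^\Phi w_0$ carries a factor $1/m\le C/N$ by Lemma \ref{Waves}(b). This proves \eqref{Err}.

\subsection*{The Linearized Problem}
An \emph{unknown} is a pair $U=(v,X)$. Here $v$ is a function on $\Omega_0$, of class $H^1$ away from the origin. The vector field $X$ on $\R^3\setminus\{0\}$ is of class $H^3$ away from the origin and is supported in the layer $\{\dist(x,\Gamma)\le\varrho\}$. A \emph{test function} is an element $z\in H^1(\Omega_0)$ that vanishes near the origin.

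Let $\Psi=\mathrm{id}+X$. The weak form of \eqref{Neu} on $\Psi(\Omega_0)$, with $\lambda=1$, pulls back to
\[
\mathcal B_X(u,z)=\int_{\Omega_0}\big(D\Psi^{-T}\nabla u\cdot D\Psi^{-T}\nabla z-uz\big)\det D\Psi\,dx .
\]
We want $\mathcal B_X(u_0+v,z)=0$ for all test functions. The part of this expression that is linear in $U$ is
\[
\mathcal A(U;z)=\mathcal B_0(v,z)+\int_{\Omega_0}\big[(\nabla u_0\cdot\nabla z-u_0z)\Div X-(DX+DX^T)\nabla u_0\cdot\nabla z\big]dx .
\]
Suppose that $u_0$ and $z$ are smooth Neumann solutions near the support of $X$. Then the tensor $(\nabla u_0\cdot\nabla z-u_0z)I-\nabla u_0\otimes\nabla z-\nabla z\otimes\nabla u_0$ is divergence free, and we obtain Hadamard's formula
\begin{equation}\label{Had}
\mathcal A((0,X);z)=\int_{\partial\Omega_0}(\nabla u_0\cdot\nabla z-u_0z)\,X\cdot\nu .
\end{equation}
The same formula holds for harmonic functions if the terms $u_0z$ are omitted.

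Let $\|\cdot\|$ denote the norm of $L^2(d\mu)$, where $d\mu=\varrho^{-3}dx$. Put $|v|_1^2=v^2+\varrho^2|\nabla v|^2$ in $\Omega_0$ and $|v|_1=0$ outside, and set
\[
|U|^2=e^{-2\phi}|v|_1^2+\sum_{j=0}^3\varrho^{2j-2}|\nabla^jX|^2,\qquad [z]=\varrho\,e^\phi\,\dep^{-1}|z|_1 .
\]
To localize in $t$ we use $\psi(t)=-\sqrt{1+\Lambda^2(t-t_0)^2}$. All estimates are uniform in $t_0\in\R$. The following Carleman estimate is proved in Appendix B.

\begin{lemma}\label{Carl}
Let $z$ be a test function supported in $\{t\le-1,\ \dist(x,\Gamma)\ge\varrho\}$, and let $G\ge0$. If $|\mathcal B_0(v,z)|\le\int Ge^{-\phi}|v|_1\,d\mu$ for all test functions $v$, then $\|e^\psi[z]\|\le C\|e^\psi G\|$.
\end{lemma}

The freedom to move the boundary allows us to remove the restriction on the support.

\begin{prop}\label{Apriori}
There is a constant $C_*$ such that, for each $\Lambda$ and each sufficiently large $m$, there is $C_{\Lambda,m}\ge C_*$ with the following property for all $T\ge5$. Let $W=C_*$ for $t\le-3$ and $W=C_{\Lambda,m}$ for $t>-3$. Suppose that a test function $z$ and a function $G\ge0$ satisfy
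\begin{equation}\label{Hyp}
|\mathcal A(U;z)|\le\int G|U|\,d\mu
\end{equation}
for all unknowns $U$ that vanish near the origin. Then $\|e^\psi[z]\|\le\|We^\psi G\|$.
\end{prop}

\begin{proof}
\emph{Step 1: the boundary layer.} We claim that for each $\gamma>0$ there is $K$ such that, if $m\ge K^2$, $x_0\in\Gamma$, $|x_0|\le1$ and $\varrho_0=\varrho(x_0)$, then
\begin{equation}\label{Layer}
\int_{B(x_0,10\varrho_0)}[z]^2d\mu\le\int_{B(x_0,K\varrho_0)}\Big(\frac{\gamma\,[z]^2}{(1+|x-x_0|/\varrho_0)^4}+KG^2\Big)d\mu .
\end{equation}
Otherwise take counterexamples with $K\to\infty$ and left side equal to $1$. Move $x_0$ to the origin, dilate by $1/\varrho_0$, and let $x_1$ be the outward radial direction. Put $\Phi_0=\Phi(\log|x_0|)$.

Up to refinement, our surface waves form a compact family. So along a subsequence the domains converge smoothly on compact sets to $\R\times\Sigma$, and $e^{-\Phi_0}u_0$ converges to the harmonic function $u_\infty=e^{x_1}w(x_2,x_3)$. Here $\Sigma$ and $w$ are a translate and dilate of the domain and the function of one of these waves.

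The functions $\varrho_0e^{\Phi_0}z$ are locally bounded in $H^1$ up to the boundary, and $G\to0$ locally in $L^2$. Let $z_\infty$ be a weak limit. Taking $X=0$ in \eqref{Hyp} shows that $z_\infty$ is harmonic with the Neumann condition, hence smooth up to the boundary. It also gives a Caccioppoli inequality, which together with Rellich's theorem shows that $z_\infty\not\equiv0$. Taking $v=0$ in \eqref{Hyp}, passing to the limit and using \eqref{Had}, we get the first of the relations
\[
\nabla u_\infty\cdot\nabla z_\infty=0,\qquad |z_\infty|\le C_\gamma e^{-x_1}(1+|x|)^2\qquad\text{on }\R\times\partial\Sigma .
\]
The second follows from the failure of \eqref{Layer} and local boundedness.

The bounded field $e^{-x_1}\nabla u_\infty=(w,\nabla w)$ is tangent to $\R\times\partial\Sigma$, and $z_\infty$ is constant along its trajectories there. Since $w$ does not decrease along a trajectory, $x_1$ grows at least linearly along any trajectory that starts where $w>0$. The decay of $z_\infty$ then forces $z_\infty=0$ at the starting point. The open set of boundary points with $w>0$ is nonempty, by Cauchy uniqueness and antiperiodicity. So $z_\infty$ has zero Cauchy data on an open set and vanishes identically. This contradiction proves \eqref{Layer}.

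\emph{Step 2: the outer part.} For fixed $m$ and $\gamma'>0$ we claim that
\begin{equation}\label{Outer}
\int_{t>-2}[z]^2d\mu\le\gamma'\int_{t>-3}[z]^2d\mu+C_{m,\gamma'}\int_{t>-3}G^2d\mu .
\end{equation}
If not, the same compactness argument, now on the fixed domain $\Omega_0\cap\{t>-3\}$, gives a solution $z_\infty\not\equiv0$ of $(\Delta+1)z_\infty=0$. It satisfies the Neumann condition on $\partial\Omega_0\cap\{t>-3\}$, so it is bounded on $\{t\ge-2\}$. By \eqref{Had}, $\nabla u_0\cdot\nabla z_\infty=u_0z_\infty$ on $\Gamma\cap\{t>-3\}$.

Follow the flow of $\nabla u_0=\nabla(\mathsf jY)$ from a point of $\Gamma\cap\{t>-2\}$ where $u_0>0$. Both $u_0$ and $|x|$ increase, and $|x|$ never reaches $R$ because $\mathsf j'(R)=0$. Along this trajectory $\dot z_\infty=u_0z_\infty$, so boundedness forces $z_\infty=0$. Cauchy uniqueness again gives a contradiction.

\emph{Step 3.} Let $S=\|e^\psi[z]\|^2$, which is finite. Let $S_1$ and $S_2$ be the parts of this integral over $\{t\le-1,\ \dist(x,\Gamma)\le3\varrho\}$ and over $\{t>-2\}$. Take a cutoff $\chi_0$ that is supported in the region of Lemma \ref{Carl} and equals $1$ on $\{t\le-2,\ \dist(x,\Gamma)\ge3\varrho\}$. Since $\dep\le CN$, we can arrange that $\dep\varrho|\nabla\chi_0|\le C$. We have
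\[
\mathcal B_0(v,\chi_0z)=\mathcal B_0(\chi_0v,z)+\int\nabla\chi_0\cdot(z\nabla v-v\nabla z)\,dx .
\]
So Lemma \ref{Carl} applies to $\chi_0z$ with $CG+C[z]1_{\{\nabla\chi_0\ne0\}}$ in place of $G$, and
\[
S\le C\big(\|e^\psi G\|^2+S_1+S_2\big).
\]
If $m$ is large in terms of $K$ and $\Lambda$, then $e^\psi$ and $\varrho$ vary by a factor at most $2$ on each ball in \eqref{Layer}. Integrating \eqref{Layer} over $\Gamma\cap B_1$ against $e^{2\psi}\varrho^{-2}d\HH^2$ gives $S_1\le C\gamma S+C_K\|e^\psi G\|^2$. We fix $\gamma$, and hence $K$, independently of $\Lambda$, so that the first term is absorbed. Since $e^\psi$ varies by a factor depending only on $\Lambda$ and $m$ in the outer part, \eqref{Outer} with a small $\gamma'=\gamma'(\Lambda,m)$ takes care of $S_2$.
\end{proof}

We now solve the linearized equation by duality, as in H\"ormander's method \cite{H}. For $E:\Omega_0\to\R^4$ put
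\[
\langle E,z\rangle=\int\varrho\, e^\phi\,\dep^{-1}E\cdot(z,\varrho\nabla z)\,d\mu,\qquad\text{so that}\qquad|\langle E,z\rangle|\le\int|E|\,[z]\,d\mu .
\]
For $i\in\mathbb Z$, let $1_i$ be the indicator of $\{i\le\Lambda t<i+1\}$, and set
\[
\omega_i=\max(1,e^{T+i/\Lambda}),\qquad\|E\|_*=\sup_i\omega_i\|1_iE\| .
\]

\begin{lemma}\label{Inverse}
There is a linear map $\mathcal R$, from $\{E:\|E\|_*<\infty\}$ to unknowns, such that $\mathcal A(\mathcal RE;z)=\langle E,z\rangle$ for all test functions $z$, and $\|W^{-1}|\mathcal RE|\|_*\le C\|E\|_*$.
\end{lemma}

\begin{proof}
Fix $i$ and take $t_0=i/\Lambda$ in $\psi$. Let $H$ be the Hilbert space of unknowns with norm $\|W^{-1}e^{-\psi}|U|\|$. For a test function $z$, let $U_z\in H$ represent the bounded functional $\mathcal A(\cdot\,;z)$. Then \eqref{Hyp} holds with $G=W^{-2}e^{-2\psi}|U_z|$. Proposition \ref{Apriori} gives $\|e^\psi[z]\|\le\|U_z\|_H$, and so
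\[
|\langle1_iE,z\rangle|\le C\|1_iE\|\,\|U_z\|_H .
\]
By the Riesz theorem, the closure of $\{U_z\}$ contains a unique $U^i$ with $\mathcal A(U^i;z)=\langle1_iE,z\rangle$ for all $z$. It depends linearly on $E$, and $\|U^i\|_H\le C\|1_iE\|$. Thus
\[
\|1_lW^{-1}|U^i|\|\le Ce^{-|i-l|}\omega_i^{-1}\|E\|_*\qquad(l\in\mathbb Z).
\]
Since $\omega_l\le e^{|i-l|/2}\omega_i$, we may take $\mathcal RE=\sum_iU^i$.
\end{proof}

\subsection*{Proof of Theorem \ref{T2}}

\emph{Step 1: an exact solution.} By Green's formula and \eqref{Err}, we can write $\mathcal B_0(u_0,z)=\langle E^0,z\rangle$, where $E^0$ is supported in $\{t\le1-T\}$ and $|E^0|\le CN^{-1}\dep\, e^{-\dep}$. Here the integral over $\Gamma$ is turned into a volume integral by the fundamental theorem of calculus along meridian arcs of length $\varrho$. Since $d\mu=N^3dt\,d\omega$, and $\int\dep^2e^{-2\dep}d\omega\le C/N$ on each spherical section,
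\begin{equation}\label{E0}
\|E^0\|_*\le C\Lambda^{-1/2}.
\end{equation}
Expanding the coefficients of $\mathcal B_X$ in $DX$ gives
\[
\mathcal B_X(u_0+v,z)=\langle E^0,z\rangle+\mathcal A(U;z)+\langle\mathcal Q(U),z\rangle .
\]
The remainder $\mathcal Q(U)$ is at least quadratic in $U$. It is supported in the layer, where $\dep\le C$ and $|u_0|_1\le Ce^\phi$. Hence, when $|DX|,|DX'|\le1/2$,
\[
|\mathcal Q(U)-\mathcal Q(U')|\le C(|DX|+|DX'|)|U-U'|+C|DX-DX'|\,|U| .
\]
In $\{t>0\}$ we allow these constants to depend on $m$.

By Sobolev's inequality, $\varrho^{-1}|X(x)|+|DX(x)|\le C\|1_{B(x,\varrho)}|U|\|$. Now $W=C_*$ for $t\le-3$, while $\omega_i\ge e^{T-4}$ for $i/\Lambda\ge-4$. By choosing $T$ large we can therefore absorb every constant that depends on $\Lambda$ and $m$. For $\mathcal RE=(v,X)$, and for $\|E\|_*$ and $\|E'\|_*$ small, Lemma \ref{Inverse} then yields
\begin{gather*}
\sup_i\|1_i|\mathcal RE|\|+\sup\big(\varrho^{-1}|X|+|DX|\big)\le C\|E\|_*,\\
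\|\mathcal Q(\mathcal RE)-\mathcal Q(\mathcal RE')\|_*\le C(\|E\|_*+\|E'\|_*)\|E-E'\|_* .
\end{gather*}
By \eqref{E0}, for large $\Lambda$ the map $E\mapsto-E^0-\mathcal Q(\mathcal RE)$ is a contraction of a ball of radius $C\Lambda^{-1/2}$. Its fixed point gives an unknown $(v,X)$ with $\mathcal B_X(u_0+v,z)=0$ for all test functions $z$.

\emph{Step 2: the domain and the eigenfunction.} With $X(0)=0$, the field $X$ is $C\Lambda^{-1/2}$-Lipschitz on $\R^3$. The graph that defines $\Omega_0$ near the origin has a Lipschitz constant independent of $\Lambda$. So, for large $\Lambda$, the map $\Psi$ takes it to a Lipschitz graph. Away from the origin $\Psi$ is a $\mathcal C^1$ diffeomorphism. Hence $\Omega=\Psi(\Omega_0)$ is a bounded Lipschitz domain, and it contains $B(re_3,c_0r)$ for some $c_0\in(0,1)$ and all small $r$.

Put $u=(u_0+v)\circ\Psi^{-1}$. On a ball of radius $\varrho$ centered on $\Gamma\cap B_1$, the norm of $e^{-\phi}u_0$ is at least $c$, while that of $e^{-\phi}v$ is at most $C\Lambda^{-1/2}$. So $u\not\equiv0$. From now on all parameters are fixed, and constants may depend on them. By \eqref{alpha}, $\phi\le\Phi(t)\le C-ce^{-\alpha t}$, and therefore
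\begin{equation}\label{Flat}
\int_{\Omega\cap B_r}(u^2+|\nabla u|^2)\,dx\le Ce^{-cr^{-\alpha}} .
\end{equation}
In particular $u\in H^1(\Omega)$. Test functions are dense in $H^1(\Omega_0)$, so $u$ solves \eqref{Neu} with $\lambda=1$. By \eqref{Flat} it vanishes to infinite order at the origin.

\emph{Step 3: the nodal set.} We use a theorem of Logunov, Lakshmi Priya and Sartori \cite[Theorem 1.2]{LLS}, with exponent $2/3$. If $h\not\equiv0$ is harmonic in $B(p,4s)\subset\R^4$ and $h(p)=0$, then
\[
\HH^3(Z_h\cap B(p,2s))\ge cs^3\big(L(p,s)-L(p,s/2)\big)^{2/3},
\]
where again $L(p,s)=\log\sup_{B(p,s)}|h|$. Suppose that $\HH^2(Z_u)<\infty$, and take $h=u(x)e^{x_4}$. The left side is then at most $Cs$, so $L(p,s)-L(p,s/2)\le Cs^{-3}$.

Let $p_r=(re_3,0)$, $c_1=c_0/1000$ and $\rho=c_1r$. We claim that, for small $r$,
\[
L(p_r,3\rho)-L(p_r,\rho)\le Cr^{-3}.
\]
If $h$ has no zero in $B(p_r,4\rho)$, this follows from Harnack's inequality. If $p$ is such a zero, then
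\[
L(p_r,40\rho)-L(p_r,10\rho)\le L(p,48\rho)-L(p,6\rho)\le Cr^{-3},
\]
and the claim follows from the interior monotonicity of the doubling index.

For $r'=r/(1+c_1)$ we have $B(p_r,c_1r)\subset B(p_{r'},3c_1r')$. Iterating the claim gives $L(p_r,c_1r)\ge-Cr^{-3}$ along a geometric sequence $r\to0$. Since $\alpha>3$, this contradicts \eqref{Flat}. Hence $\HH^2(Z_u)=\infty$. \qed

\begin{appendices}
\section{Construction of the Surface Waves}

\begin{proof}[Proof of Lemma \ref{Waves}(a)]
For a smooth, even, $\pi$-periodic function $f$, let $S_f=\{0<y_1<\pi/2,\ y_2>f(y_1)\}$. Let $\lambda_j^+(f)$ be the min-max values of the Dirichlet integral on the functions in $H^1(S_f)$ that vanish on the side $y_1=\pi/2$. Define $\lambda_j^-(f)$ in the same way using the side $y_1=0$. In both cases
\begin{equation}\label{Wirt}
\int|\partial_1w|^2dy_1\ge\int w^2dy_1
\end{equation}
on each horizontal section above $\max f$, so the spectrum below $1$ is discrete. An eigenfunction with eigenvalue $\eta^2<1$ extends, by even and odd reflections, to a surface wave. Indeed, above $\max f$ it has the expansion
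\begin{equation}\label{Four}
w=\sum_{k\ \mathrm{odd}}c_ke^{iky_1-\sqrt{k^2-\eta^2}\,y_2}.
\end{equation}

Write $g_l=\cos(2ly_1)$ and let $H>0$. We need four facts.
\begin{enumerate}
\item[(i)] $\lambda_j^\pm(Hf)$ does not increase with $H$. This follows by stretching the variable $y_2$.
\item[(ii)] $\lambda_j^-(Hf)\le Cj^2/H^2$ for $f$ in the convex hull of $g_1,g_2,g_3$. To see this, test with functions of $y_2$ supported in $(H/2,H)$. They vanish on the side $y_1=0$ because $f(0)=1$. The sections of $S_{Hf}$ at these heights have length at least $\pi/6$, because $f\ge-1$ has mean zero.
\item[(iii)] Translation by $\pi/2$ exchanges the two signs. So the bound in (ii) holds for $\lambda_j^+$ on the segment from $-g_1$ to $g_2$, and $\lambda_1^+(Hg_2)=\lambda_1^-(Hg_2)$.
\item[(iv)] $\lambda_1^+(Hg_1)\ge1$. Indeed, every section of $S_{Hg_1}$ is an interval ending at $y_1=\pi/2$, so \eqref{Wirt} holds on all of them.
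\end{enumerate}

Choose $f_0=-H_0g_1$ with $\eta_0^2:=\lambda_1^+(f_0)<1/9$. Let $w_0$ be the positive ground state, normalized in $L^2(S_{f_0})$. The refinement of this wave, translated by $\pi/2$, has boundary $H_0g_3/3$ and is an eigenfunction for the sign $-$. Thus $9\eta_0^2=\lambda_J^-(H_0g_3/3)<1$ for some $J$.

Take $H\ge H_0$ large in terms of $J$. By (i) and (iii), $\lambda_1^+<1$ along the polygonal path $f_0\to-Hg_1\to Hg_2$. Continue along the segment from $Hg_2$ to $Hg_1$, on which $\lambda_J^-<1$ by (ii). The continuous function $\lambda_1^+-\lambda_J^-$ is nonpositive at the start of this segment, by (iii), and positive at its end, by (iv). Stop at its first zero $f_*$. By (ii) and (i), $\lambda_J^-<1$ along the path $f_*\to Hg_3\to H_0g_3/3$. We follow the eigenvalue $\lambda_1^+$ up to $f_*$, and the eigenvalue $\lambda_J^-$ afterwards.

After the shear $y_2\mapsto y_2-f(y_1)$, the quadratic forms on each segment have a fixed domain and depend polynomially on the parameter. By analytic perturbation theory \cite[Chapter VII]{K}, the discrete eigenvalues and their eigenfunctions are locally given by analytic branches. Two eigenvalue branches either coincide or meet at isolated points. So the path splits into finitely many closed intervals, on each of which we have an analytic family of surface waves.

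At a junction we have two waves with the same $f$ and $\eta$. If they are linearly independent, we join them by a line segment. If they are proportional, we multiply the later family by a constant. In this way we reach a nonzero multiple of the translated refinement. We then deform the modulus of this multiple to $1$ and undo the translation continuously, translating by a further $\pi$ if the sign is wrong.

Finally we reparametrize the path so that it is stationary near the junctions and endpoints. It is then smooth, by elliptic regularity. Since $\max_s\eta_s<1$, the expansion \eqref{Four} gives the decay of all derivatives for some $\kappa\in(0,1/4]$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Waves}(b)]
Let $\tilde\eta^2$ be the minimum of $\int|\nabla Y|^2/\int q_mY^2$ on $S_{f_0}$, for the sign $+$. It is attained because $q_m\to0$ at infinity. Let $Y$ be the positive minimizer with $\|Y\|_2=1$, extended by reflections. We have $q_m\le1+C/m$ and $|q_m-1|\le C(1+|y_2|)/m$. The first inequality bounds $\tilde\eta$ from below, and testing with $w_0$ bounds it from above. This gives $\tilde\eta=\eta_0+O(1/m)$.

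Suppose that $g\in H^1(S_{f_0})$ solves $-\Delta g=Vg+g'$ with these boundary conditions, and that $0\le V\le1/4$. Test with $e^{2\gamma\min(y_2,l)}g$, use \eqref{Wirt}, and let $l\to\infty$. This gives the Agmon estimate
\[
\|e^{\gamma y_2}g\|_2\le C\big(\|g\|_2+\|e^{\gamma y_2}g'\|_2\big)\qquad(0\le\gamma\le1/2).
\]
In particular $\|e^{y_2/2}Y\|_2\le C$. Hence the right side of
\[
(\Delta+\eta_0^2)(Y-w_0)=(\eta_0^2-\tilde\eta^2q_m)Y
\]
is $O(1/m)$ in $L^2$, even after multiplication by $e^{y_2/4}$. The eigenvalue $\eta_0^2$ is simple and isolated, so $\|Y-w_0\|_2\le C/m$. The Agmon estimate improves this to $\|e^{y_2/4}(Y-w_0)\|_2\le C/m$. Local elliptic regularity gives the pointwise bounds.
\end{proof}

\section{A Carleman Estimate in a Narrow Cone}

\begin{proof}[Proof of Lemma \ref{Carl}]
In Steps 1 and 2, $z$ is any $H^2$ function with compact support in $\Omega_0\cap\{t<0\}$. We work on $\R\times S^2$ with the product metric, its Laplacian $\Delta_c$, and the norm $\|\cdot\|_c$ of $L^2(dt\,d\omega)$. We write $o(1)$ for quantities that tend to zero as $m\to\infty$, with $b$ and $\Lambda$ fixed, uniformly in $T$ and $t_0$.

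\emph{Step 1.} Let $\varphi=\phi+\psi+\log(\varrho N^{-1/2})$. The derivatives of $\varphi-\phi$ of orders $1$ to $4$ are bounded in terms of $\Lambda$. On $\Omega_0$ we have $|\beta|\le1/b$, $|\nabla\beta|\le1/3$, and $-\Hess\beta\ge b/2$ on the sphere. So, for large $b$ and $m$,
\begin{gather*}
N/2\le\varphi_t\le2N,\qquad|\nabla_\omega\varphi|\le N/3,\qquad|\Delta_c\varphi|+|\Delta_c^2\varphi|\le CN,\\
\Hess\varphi(\xi,\xi)\ge\tfrac b2N|\xi_\omega|^2-C_1N|\xi|^2 .
\end{gather*}
Here $C_1$, and $C_2$ below, depend only on the family of waves and not on $b$.

Put $V=e^\varphi z$. Then $e^\varphi\Delta_cz=SV+AV$, where $S=\Delta_c+|\nabla\varphi|^2$ and $A=-2\nabla\varphi\cdot\nabla-\Delta_c\varphi$. Set
\[
P=\int(N|\nabla V|^2+N^3V^2),\qquad P_\omega=\int N|\nabla_\omega V|^2 .
\]
Integration by parts gives
\[
2\int SV\,AV=\int4\Hess\varphi(\nabla V,\nabla V)+\big(4\Hess\varphi(\nabla\varphi,\nabla\varphi)-\Delta_c^2\varphi\big)V^2\ge2bP_\omega-C_2P .
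\]
Multiplying $SV$ by $NV$ and integrating, we get
\[
\int N^3V^2\le4\int N|\nabla V|^2+o(1)\big(P+\|SV\|_c^2\big).
\]
The definition of $A$ gives $|V_t|\le|\nabla_\omega V|+N^{-1}|AV|+C|V|$, and so
\[
\int N|\nabla V|^2\le3P_\omega+o(1)\big(P+\|AV\|_c^2\big).
\]
Together these yield $P\le20P_\omega+o(1)(\|SV\|_c^2+\|AV\|_c^2)$. We now fix $b\ge10(C_2+1)$ and conclude that $\|e^\varphi\Delta_cz\|_c^2\ge P+\frac12\|AV\|_c^2$. Moreover $|x|^2(\Delta+1)=\Delta_c+\partial_t+e^{2t}$, and $\|e^\varphi(\partial_t+e^{2t})z\|_c^2\le o(1)P$. Therefore
\begin{equation}\label{C1}
P+\|\nabla\varphi\cdot\nabla V\|_c^2\le C\|e^\varphi|x|^2(\Delta+1)z\|_c^2 .
\end{equation}

\emph{Step 2.} We have $|\partial_t\dep|\le C\dep$ and $|\nabla\beta|^2=b^2\vartheta_0^2-2b\beta$. Hence $-\nabla\varphi\cdot\nabla\dep\ge cN^2-CN\dep$, and
\[
\Div(N^2\dep^{-1}\nabla\varphi)\ge cN^4\dep^{-2}-CN^3 .
\]
Multiply by $V^2$, integrate by parts and use the Cauchy--Schwarz inequality. This gives the Hardy inequality $\int N^4\dep^{-2}V^2\le C(P+\|\nabla\varphi\cdot\nabla V\|_c^2)$. Combined with \eqref{C1} and written in terms of $d\mu=N^3dt\,d\omega$, it becomes
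\begin{equation}\label{C2}
\|e^\psi\varrho\, e^\phi\,\dep^{-1}z\|\le C\|e^\psi\varrho^3e^\phi(\Delta+1)z\| .
\end{equation}

\emph{Step 3.} Now let $z$ and $G$ be as in the lemma. Take a partition of unity $\chi_i$ near the support of $z$, subordinate to balls $B^i=B(x_i,\varrho(x_i)/100)$ whose triples have bounded overlap. On each triple, $\varrho$, $\dep$, $e^\phi$ and $e^\psi$ are comparable to constants. Let $z_i$ be the Newtonian potential solving $\Delta z_i=\chi_i(\Delta+1)z$, multiplied by a cutoff that equals $1$ on $2B^i$ and is supported in $3B^i$.

After rescaling $B^i$ to unit size, the hypothesis is a bound for $\chi_i(\Delta+1)z$ in $H^{-1}$. The $H^1$ estimate for the potential therefore gives
\[
\|\varrho\, e^\phi|z_i|_1\|+\big\|\varrho^3e^\phi\big((\Delta+1)z_i-\chi_i(\Delta+1)z\big)\big\|\le C\|1_{B^i}G\| .
\]
Thus $z-\sum_iz_i$ belongs to $H^2$, and it has compact support in $\Omega_0\cap\{t<0\}$. Applying \eqref{C2} to it gives $\|e^\psi\varrho\, e^\phi\dep^{-1}z\|\le C\|e^\psi G\|$. Caccioppoli's inequality on the balls $B^i$ gives the same bound with $\varrho\nabla z$ in place of $z$.
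\end{proof}
\end{appendices}

\end{document}
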